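\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\dbar{\overline\partial}
\def\ddbar{i\partial\overline\partial}
\let\wt=\widetilde
\let\wh=\widehat
\let\ep=\varepsilon
\newcommand\cF{{\mathcal F}}
\newcommand\cB{{\mathcal B}}
\newcommand\cH{{\mathcal H}}
\newcommand\cN{{\mathcal N}}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\title[Canonical bundles and the bottom of the spectrum]{Canonical Bundles, the Bottom of the Spectrum\\ and a Sharp Uniruledness Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
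\maketitle

\section{Introduction}

\noindent The canonical bundle of a compact K\"ahler manifold which is not uniruled is pseudo-effective. This is due to Boucksom--Demailly--P\u aun--Peternell \cite{BDPP} in the projective case and to Ou \cite{Ou} in general; Cao and P\u aun \cite{CP25} extended it to the quotients of the cotangent tensors. In particular, a K\"ahler metric of positive mean scalar curvature forces the manifold to be uniruled, cf.\ \cite{HW}. Here we ask \emph{how} positive the canonical bundle must be in the absence of a covering family of rational curves. We give a sharp answer in terms of the coverings of the manifold, by means of three theorems.

For a compact K\"ahler manifold $(X,\omega)$ of dimension $n$, the mean value of the Riemannian scalar curvature is
\[
S(\omega)=-4\pi n\,\frac{c_1(K_X)\cdot\{\omega\}^{n-1}}{\{\omega\}^n}.
\]
All manifolds and coverings below are connected, and coverings are unramified. The bottom of the spectrum of a complete manifold $M$ is
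\[
\lambda_0(M)=\inf\Big\{\int_M|\nabla f|^2dV : f\in\mathcal C_c^\infty(M),\ \int_Mf^2dV=1\Big\}.
\]

\begin{theorem}\label{main}
Let $X$ be a projective manifold of dimension $n$ which is not uniruled. For every K\"ahler metric $\omega$ on $X$ and every covering $\wt X\to X$, we have
\begin{equation}\label{ineq}
\lambda_0(\wt X,\omega)\leq -\frac{n}{4(n+1)}\,S(\omega).
\end{equation}
\end{theorem}

The constant is optimal in every dimension: the complex hyperbolic ball with scalar curvature $-4n(n+1)$ has $\lambda_0=n^2$. The hypothesis cannot be dropped, as the product of a hyperbolic curve with a small sphere shows. Thus the strict inequality
\[
S(\omega)+\frac{4(n+1)}n\lambda_0(\wt X,\omega)>0
\]
is a sharp criterion for uniruledness.

Inequalities of this kind go back to Cheng \cite{Cheng}. On a complete K\"ahler manifold, the bound $\lambda_0\le n^2$ was proved by Li--Wang \cite{LW} under a lower bound for the bisectional curvature, and by Munteanu \cite{Mun} under the hypothesis ${\rm Ric}\geq-2(n+1)$. Bounds in terms of a pointwise lower bound for the scalar curvature, modelled on the real hyperbolic space, were obtained under topological assumptions in \cite{Dav,MW,WZ}. In Theorem \ref{main} there is no pointwise curvature hypothesis, and no spin or asphericity assumption. The right-hand side of \eqref{ineq} only depends on the cohomology class of $\omega$.

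\medskip

\noindent The second theorem treats the non-projective case. We use Campana's core fibration \cite{Cam}, whose general fibers are special manifolds.

\begin{theorem}\label{kahler}
Let $(X,\omega)$ be a compact K\"ahler manifold which is not uniruled, and let $\wt X\to X$ be a Galois covering with group $G$. Let $d$ be the dimension of the base of the core of $X$. Assume that the fundamental group of a general fiber of the core has amenable image in $G$. Then
\[
\lambda_0(\wt X,\omega)\leq -\frac{d}{4(d+1)}\,S(\omega).
\]
\end{theorem}

The assumption holds if $G$ is linear \cite{Cam}, or if $\dim X-d\leq 3$ \cite{CC}. Campana's abelianity conjecture implies that it always holds, and a proof of this conjecture is given in the preprint \cite{OAI}. Granting that result, which we do not use otherwise, \eqref{ineq} holds for every non-uniruled compact K\"ahler manifold. Indeed, $\lambda_0$ is largest for the universal covering.

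\medskip

\noindent Both inequalities come from our third theorem, which provides pluricanonical forms with optimal decay. Fix an ample line bundle $A$. We denote by $\mathbf B_-(K_X)$ the union of the stable base loci of $K_X+\delta A$, for all rational $\delta>0$. It is a countable union of proper subvarieties if $K_X$ is pseudo-effective, and it is empty if $K_X$ is nef. Bundles and metrics on a covering are pulled back from the base.

\begin{theorem}\label{sections}
Let $X$ be a projective manifold of dimension $n$ with $K_X$ pseudo-effective, and let $\wt X\to X$ be a covering. Let $c>\frac n{n+1}$.
\begin{itemize}
\item[(1)] Let $\ep>0$, and let $x_0\in\wt X$ be a point which does not lie over $\mathbf B_-(K_X)$. Then there exist positive integers $m,k$ with $k\leq\ep m$ and a section $s\in H^0(\wt X,mK_X+kA)$ such that
\[
s(x_0)\neq0,\qquad \int_{\wt X}|s|^{2c/m}dV<\infty .
\]
\item[(2)] If $X$ is of general type, then for some $m>0$ there exists a non-zero section $s\in H^0(\wt X,mK_X)$ such that $|s|^{2c/m}$ is integrable.
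\end{itemize}
\end{theorem}

The case $c=1$ of (2) says that $\wt X$ carries a pluricanonical form with finite intrinsic $L^{2/m}$ norm. For comparison, the $L^2$ sections of $mK_X$ used by Gromov \cite{Gro} and Koll\'ar \cite{Kol} correspond to $c=m$. The threshold $\frac n{n+1}$ cannot be lowered for ball quotients, see Remark \ref{sharp}.

We mention two further consequences. The second one adds a spectral term to the algebraicity criterion of Campana--P\u aun \cite{CP19}.

\begin{cor}\label{curves}
Let $X$ be a projective manifold of dimension $n$ with $K_X$ nef. Let $j:C\to X$ be a holomorphic map from a compact Riemann surface of genus $g\geq2$, which is injective on fundamental groups. Then $\deg j^\star K_X\geq(1+\frac1n)(g-1)$.
\end{cor}

\begin{cor}\label{fol}
Let $\cF$ be a regular foliation of rank $r\geq1$ on a projective manifold $X$, endowed with a K\"ahler metric. Suppose that the scalar curvature of the leaves is at least $-\Lambda$, where $\Lambda\in\mathbb R$. If the universal covering $M$ of each leaf satisfies $\lambda_0(M)>\frac{r}{4(r+1)}\Lambda$, then $\cF$ contains a non-zero algebraic foliation whose general leaves have rationally connected closures.
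\end{cor}

\medskip

\noindent Let us indicate where the number $\frac n{n+1}$ comes from. As in \cite{Ou,CP25}, the geometric input is the conservation of Monge--Amp\`ere mass. We apply it on $\wt X$, to the extremal function of a fixed ball with respect to the form $a\omega$, and we let $a\to0$. This function vanishes outside a set $U_a$ of volume $O(a^{-n})$.

On the other hand, the Bergman kernel of a positive adjoint bundle has $L^2$ mass $O(a^\tau)$ outside $U_a$, for every $\tau<1$. For this we use the method of Donnelly--Fefferman \cite{DF}, in the form given by Berndtsson--Charpentier \cite{BC}. A similar estimate on bounded hyperconvex domains appears in the work of Chen \cite{Chen}.

The exponents $n$ and $1$ depend neither on the amount of positivity nor on the singularities of the metric. We can therefore use each Bergman kernel as a weight for the next one, as in the $L^{2/m}$ extension theorem of Berndtsson--P\u aun \cite{BP}. H\"older's inequality improves the integrability at each step, and the limiting exponent is $\frac{2}{m}\cdot\frac n{n+1}$. For Theorem \ref{kahler} we carry out this construction on the base of the core, and we return to $K_X$ by the theorem of Cao--P\u aun.

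\section{Some Preliminary Results}

If $(L,h)$ is a Hermitian line bundle, its curvature form $\Theta(L)$ represents $2\pi c_1(L)$, and $\ddbar\log|s|^2\geq-\Theta(L)$ for each non-zero holomorphic section $s$. Equality holds where $s\ne0$. With these conventions, on a K\"ahler manifold we have
\[
\Delta=2\tr_\omega\ddbar,\qquad \Scal=-2\tr_\omega\Theta(K).
\]
If $(Y,\omega)$ is compact of dimension $e$, we set
\[
\deg_\omega L:=4\pi e\,\frac{c_1(L)\cdot\{\omega\}^{e-1}}{\{\omega\}^e},
\]
so that $S(\omega)=-\deg_\omega K_Y$.

We say that a complete K\"ahler manifold $(M,\omega)$ is \emph{admissible} if it has a smooth proper function $\rho:M\to[0,\infty)$ with bounded gradient and bounded Hessian. A complete K\"ahler manifold with bounded curvature is admissible \cite{Tam}. This applies to coverings of compact K\"ahler manifolds, and to coverings of leaves of regular foliations on them.

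We will use the following known facts.

\begin{proposition}\label{list}
\leavevmode
\begin{itemize}
\item[(a)] \cite{BT,GZ} A bounded psh function $u$ belongs to $W^{1,2}_{\rm loc}$. The measure $(\ddbar u)^n$ is well defined, and its mass on a compact set is bounded in terms of $\sup|u|$. If $v$ is another bounded psh function, then
\[
\big(\ddbar\max(u,v)\big)^n\geq{\bf 1}_{\{u\geq v\}}(\ddbar u)^n .
\]
Given a relatively compact ball, there exists a psh function $\wh u\geq u$ which is equal to $u$ outside the ball and satisfies $(\ddbar\wh u)^n=0$ inside.

\item[(b)] \cite[Thm 5.1]{Dem82} Let $(M,\omega)$ be a K\"ahler manifold of dimension $n$ which carries some complete K\"ahler metric. Let $F$ be a Hermitian line bundle, and let $\varphi$ be a quasi-psh function with $\Theta(F)+\ddbar\varphi\geq\delta\omega$ for some $\delta>0$. Let $\Theta$ be the absolutely continuous part of this current. If $\beta$ is a $\dbar$-closed, $L^2_{\rm loc}$ form of type $(n,1)$ with values in $F$, then $\dbar w=\beta$ has a solution such that
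\[
\int_M|w|^2e^{-\varphi}dV\leq\int_M|\beta|^2_\Theta\, e^{-\varphi}dV,
\]
provided that the right-hand side is finite. Here $|\beta|_\Theta$ is computed by measuring the $(0,1)$ factor with $\Theta$.

\item[(c)] Let $\wt X\to X$ be a covering of a compact complex manifold, and let $s$ be a holomorphic section on $\wt X$ of a line bundle coming from $X$. Choose finitely many pairs of small balls $V_j'\Subset V_j$ such that the $V'_j$ cover $X$, and let $V'_{j,\alpha}$ be the lifts of $V'_j$. For $p>0$, the mean value inequality shows that
\[
\int_{\wt X}|s|^pdV<\infty\quad\Longleftrightarrow\quad\sum_{j,\alpha}\ \sup_{V'_{j,\alpha}}|s|^p<\infty .
\]
In this case $s$ is bounded, and it is in $L^{p'}$ for all $p'\geq p$. Moreover, its pull-back to $Y\times_X\wt X$ is in $L^p$ for every holomorphic map $Y\to X$ from a compact manifold.
\end{itemize}
\end{proposition}

The next lemma turns integrability into a spectral estimate.

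\begin{lemma}\label{test}
Let $M$ be admissible. Let $f\geq0$ be a continuous integrable function, not identically zero. Assume that on the set $\{f>0\}$ it is smooth and satisfies $\Delta\log f\geq-\Lambda$, for a constant $\Lambda\in \mathbb R$. Then $4\lambda_0(M)\leq\Lambda$.
\end{lemma}

\begin{proof}
By composing $\rho/R$ with a fixed cut-off function, we obtain compactly supported smooth functions $0\le\chi_R\le 1$ which increase to $1$ and satisfy $|\Delta\chi_R|\leq C/R$. For $\delta>0$, set $\Phi(t)=\int_0^t(1-\delta/r)^+dr$, so that $0\leq\Phi(t)\leq t$. We multiply the differential inequality by $\chi_R(f-\delta)^+$, a Lipschitz function with compact support in $\{f>0\}$. Integration by parts gives
\[
\int_{\{f>\delta\}}\chi_R\frac{|\nabla f|^2}{f}\,dV\leq\Lambda\int_M\chi_R(f-\delta)^+dV+\int_M\Phi(f)\,\Delta\chi_R\,dV .
\]
The last term tends to zero as $R\to\infty$. Hence $f_\delta:=(\sqrt f-\sqrt\delta)^+$ belongs to $W^{1,2}(M)$. Since $M$ is complete, we obtain
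\[
4\lambda_0(M)\int_Mf_\delta^2\,dV\leq4\int_M|\nabla f_\delta|^2dV\leq\Lambda\int_M(f-\delta)^+dV .
\]
We conclude by letting $\delta\to0$.
\end{proof}

\begin{cor}\label{degree}
Let $\wt Y$ be a covering of a compact K\"ahler manifold $(Y,\omega)$, and let $L$ be a line bundle on $Y$. If $L$ has a non-zero holomorphic section $s$ on $\wt Y$ with $|s|^p$ integrable, then $4\lambda_0(\wt Y,\omega)\leq\frac p2\deg_\omega L$.
\end{cor}

\begin{proof}
By solving a Poisson equation on $Y$, we choose the metric on $L$ such that $2\tr_\omega\Theta(L)$ is constant, hence equal to $\deg_\omega L$. Then Lemma \ref{test} applies to $f=|s|^p$.
\end{proof}

\section{Decay of Bergman kernels on complete K\"ahler manifolds}\label{decay}

\noindent Throughout this section, $(M,\omega)$ is an admissible K\"ahler manifold of dimension $n$, and $x_0\in M$ is a fixed point. Our goal is the following statement. The function $\kappa$ in it does not depend on the bundle or on its metric.

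\begin{theorem}\label{kernel}
There exists a measurable function $\kappa:M\to[0,1]$ with the following two properties.
\begin{itemize}
\item[(i)] The function $\kappa^N$ is integrable for every $N>n$.
\item[(ii)] Let $F$ be a Hermitian line bundle. Let $\varphi$ be a quasi-psh function, smooth near $x_0$, such that $\Theta(F)+\ddbar\varphi\geq\delta\omega$ for some $\delta>0$. Assume that the space
\[
\cH=\Big\{g\in H^0(M,K_M+F):\int_M|g|^2e^{-\varphi}dV<\infty\Big\}
\]
contains a section which does not vanish at $x_0$. Then $\kappa>0$ almost everywhere, and there exists $g\in\cH$ with $g(x_0)\neq0$ such that
\[
\int_M|g|^2\,\kappa^{-\tau}e^{-\varphi}dV<\infty\qquad\text{for all }0\leq\tau<1 .
\]
\end{itemize}
\end{theorem}

Let $B$ be an open ball centered at $x_0$, relatively compact in a coordinate chart. For $0<a\leq1$, we consider the family of $a\omega$-psh functions $u\leq0$ on $M$ such that $u\leq-1$ on $B$. Let $u_a$ be the upper semicontinuous regularization of its supremum. The constant $-1$ belongs to the family, so
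\[
-1\leq u_a\leq0,\qquad u_a|_B=-1,
\]
and $u_a$ itself belongs to the family. The open sets
\[
U_a:=\{u_a<0\}
\]
contain $B$, and they increase as $a$ decreases.

\begin{lemma}\label{volume}
There exists $C>0$ such that $\Vol(U_a)\leq Ca^{-n}$ for all $0<a\leq1$.
\end{lemma}

\begin{proof}
Let $\chi:\mathbb R\to[-1,0]$ be a smooth function, equal to $-1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The Hessian of $\chi(\rho/R)$ is $O(1/R)$, so this function belongs to the family defining $u_a$ when $R$ is large. Therefore $U_a$ is relatively compact.

We consider the measure $\mu_a=(a\omega+\ddbar u_a)^n$, and we claim that it vanishes on $U_a\setminus\overline B$. Indeed, near a point of this set, $u_a$ is bounded above by a negative constant. Take a ball around the point on which a local potential of $a\omega$ has sufficiently small oscillation, and apply the last assertion of Proposition \ref{list}(a) to the sum of $u_a$ and this potential. By the maximum principle, the resulting $a\omega$-psh function is still non-positive. So it belongs to the family, and hence it equals $u_a$. The claim follows.

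Since $\max(u_a,0)=0$, Proposition \ref{list}(a) also shows that $\mu_a\leq a^n\omega^n$ on the set $\{u_a=0\}$. By Stokes' formula, $\mu_a$ and $a^n\omega^n$ have the same mass on a relatively compact neighborhood of $\overline U_a$. Thus
\[
a^n\int_{U_a}\omega^n\leq\mu_a(U_a)\leq\mu_a(\overline B).
\]
The right-hand side is bounded independently of $a$, because $|u_a|\leq1$ and $a\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
We proceed in three steps.
\medskip

\noindent $\bullet$ {\bf Step one.} \emph{Definition of $\kappa$ and $g$.}
We set
\[
\kappa(x):=\sup\{a\in(0,1]:x\in U_a\},
\]
with $\kappa(x)=0$ if there is no such $a$. Then
\begin{equation}\label{levels}
\{\kappa>a\}\subset U_a\subset\{\kappa\geq a\}.
\end{equation}
Lemma \ref{volume} gives $\int_M\kappa^NdV\leq CN\int_0^1a^{N-1-n}da$, and (i) follows.

Now let $F$ and $\varphi$ be as in (ii), and let $e$ be a holomorphic frame of $K_M+F$ near $x_0$. Let $\chi_0$ be a smooth radial function, with integral one for the Lebesgue measure $d\lambda$ of the chart. We assume that its support is contained in a small ball in $B$ centered at $x_0$, on which $e$ is defined and $\varphi$ is smooth. We define
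\[
\eta:=\chi_0\,e^{\varphi}\,|e|^{-2}\,\frac{d\lambda}{dV}\,e .
\]
By the mean value property, the scalar product in $L^2(e^{-\varphi})$ satisfies $\langle s,\eta\rangle=(s/e)(x_0)$ for every $s\in\cH$. Let $g$ be the orthogonal projection of $\eta$ on $\cH$. Our hypothesis implies that $g\neq0$, and then $(g/e)(x_0)=\|g\|^2\neq0$. The smooth section
\[
w:=\eta-g
\]
is orthogonal to $\cH$, and $\dbar w=\dbar\eta$.
\medskip

\noindent $\bullet$ {\bf Step two.} \emph{For each $0<\tau<1$ there exists $C_\tau$, independent of $a$, such that}
\begin{equation}\label{tail}
\int_{M\setminus U_a}|g|^2e^{-\varphi}dV\leq C_\tau\,a^\tau .
\end{equation}
We introduce the bounded functions
\[
v:=\frac{2a}\delta-u_a\geq\frac{2a}{\delta},\qquad\psi:=-\log v .
\]
The function $\psi$ is quasi-psh and belongs to $W^{1,2}_{\rm loc}$. By the chain rule, which is justified by local regularization of $u_a$, we have
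\[
\ddbar\psi\geq-\frac av\,\omega+i\partial\psi\wedge\dbar\psi\geq-\frac\delta2\,\omega+i\partial\psi\wedge\dbar\psi .
\]
Consequently the current $\Theta(F)+\ddbar(\varphi+\tau\psi)$, and hence its absolutely continuous part $\Theta$, is at least
\[
\frac\delta2\,\omega+\tau\, i\partial\psi\wedge\dbar\psi .
\]
It follows that, almost everywhere,
\begin{equation}\label{pointwise}
|\dbar\eta|_\Theta^2\leq\frac2\delta|\dbar\eta|^2,\qquad|\tau\,\dbar\psi\wedge w|_\Theta^2\leq\tau|w|^2 .
\end{equation}

Since $\psi$ is bounded, $\cH$ is also the space of holomorphic sections which are in $L^2(e^{-\varphi-\tau\psi})$. The section $e^{\tau\psi}w$ is orthogonal to $\cH$ for this new weight. It is therefore the solution of minimal norm of the $\dbar$-equation with right-hand side
\[
\beta:=\dbar(e^{\tau\psi}w)=e^{\tau\psi}\big(\dbar\eta+\tau\,\dbar\psi\wedge w\big).
\]
Let us write $\|\cdot\|_\star^2=\int_M|\cdot|^2e^{\tau\psi-\varphi}dV$, and note that $\|w\|_\star$ is finite. Proposition \ref{list}(b), combined with \eqref{pointwise} and the triangle inequality, gives
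\[
\|w\|_\star\leq\sqrt{2/\delta}\,\|\dbar\eta\|_\star+\sqrt\tau\,\|w\|_\star .
\]
On the support of $\eta$ we have $v\geq1$, so $\|\dbar\eta\|_\star$ is bounded independently of $a$. As $\tau<1$, the same is true for $\|w\|_\star$. Outside $U_a$ we have $w=-g$ and $e^{\tau\psi}=(2a/\delta)^{-\tau}$. This proves \eqref{tail}.
\medskip

\noindent $\bullet$ {\bf Step three.} \emph{Conclusion.}
By \eqref{levels} and \eqref{tail}, the finite measure $|g|^2e^{-\varphi}dV$ gives mass at most $C_\tau a^\tau$ to the set $\{\kappa<a\}$. Its density is positive almost everywhere, so $\{\kappa=0\}$ is a null set. By summing over the sets $\{2^{-j-1}\leq\kappa<2^{-j}\}$, we see that $\kappa^{-\tau'}$ is integrable for this measure whenever $0\le\tau'<\tau$. Since $\tau<1$ is arbitrary, (ii) is proved.
\end{proof}

\section{Proof of Theorem \ref{sections}}

We first establish a statement which does not require a compact quotient. The bundle $K_M$ is endowed with the metric induced by $\omega$.

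\begin{proposition}\label{iteration}
Let $(M,\omega)$ be an admissible K\"ahler manifold of dimension $n$, and let $x_0\in M$. Let $A$ be a Hermitian line bundle with $\Theta(A)\geq\omega$, and let $m\geq2$, $k\geq0$ be integers. Assume that there exist
\begin{itemize}
\item a bounded holomorphic section $\sigma$ of $mK_M+kA$ with $\sigma(x_0)\neq0$;
\item an $L^2$ holomorphic section $t$ of $A$ with $t(x_0)\neq0$.
\end{itemize}
Then there are numbers $c>\frac n{n+1}$, arbitrarily close to $\frac n{n+1}$, for which the bundle $L:=mK_M+(k+1)A$ has a holomorphic section $s$ with $s(x_0)\neq0$ and $\int_M|s|^{2c/m}dV<\infty$.
\end{proposition}

\begin{proof}
Let $\kappa$ be given by Theorem \ref{kernel}. For each $0\leq b<1/n$ we choose $N>n$ such that $bN<1$. We will use H\"older's inequality in the following form: if $f_i\ge0$ are integrable for some measure, and if $b_i\geq0$ are numbers with sum $q>0$, then $\big(\prod f_i^{b_i}\big)^{1/q}$ is integrable.
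\medskip

\noindent $\bullet$ {\bf Step one.} \emph{The weights.}
Let $s\in H^0(M,L)$ with $s(x_0)\neq0$, and let $1\leq q\leq m$ be a real number. The function
\begin{equation}\label{weight}
\varphi:=\Big(1-\frac1q\Big)\log|s|^2+\Big(\frac1q-\frac1m\Big)\log|\sigma|^2
\end{equation}
is quasi-psh, and it is smooth near $x_0$. Set $F:=L-K_M$. The two coefficients in \eqref{weight} are non-negative and their sum is $1-\frac1m$. So the multiples of $\Theta(K_M)$ cancel in the following estimate:
\[
\Theta(F)+\ddbar\varphi\geq\Big(\frac km+\frac1q\Big)\Theta(A)\geq\frac1m\,\omega .
\]
Hence Theorem \ref{kernel} applies as soon as $\int_M|s|^2e^{-\varphi}dV<\infty$.
\medskip

\noindent $\bullet$ {\bf Step two.} \emph{There exists a section with $s(x_0)\neq0$ and $|s|^{2/m}$ integrable.}
We consider the measure $d\nu:=|\sigma|^{2/m}dV$. It is bounded by a multiple of $dV$, so $\kappa^N$ is $\nu$-integrable. We say that $q\in[1,m]$ is \emph{attained} if there exists $s\in H^0(M,L)$ such that
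\[
s(x_0)\neq0,\qquad\int_M\Big(\frac{|s|}{|\sigma|}\Big)^{2/q}d\nu<\infty .
\]
The section $s=\sigma t$ shows that $1$ is attained.

Assume that $q$ is attained by $s$, and define $\varphi$ by \eqref{weight}. The integral above is exactly $\int_M|s|^2e^{-\varphi}dV$, so Theorem \ref{kernel} provides a section $g$. We write $P=|s|/|\sigma|$ and $Q=|g|/|\sigma|$. Then
\[
|g|^2e^{-\varphi}dV=Q^2P^{2/q-2}d\nu .
\]
Almost everywhere we have
\[
Q^2=\big(Q^2P^{2/q-2}\kappa^{-bN}\big)\cdot\big(P^{2/q}\big)^{q-1}\cdot\big(\kappa^N\big)^b ,
\]
and the three functions in parentheses are $\nu$-integrable. Therefore $Q^{2/(q+b)}$ is $\nu$-integrable. In other words, $q+b$ is attained for every $0\leq b<1/n$ with $q+b\le m$. After finitely many steps we reach $q=m$, which is our claim.
\medskip

\noindent $\bullet$ {\bf Step three.} \emph{Beyond the exponent $2/m$.}
We fix $0<b<1/n$. Assume that $s(x_0)\neq0$, and that both $|s|^{2/m}$ and $|s|^{2/q}$ are $dV$-integrable, for some $q\geq m$. We apply Theorem \ref{kernel} with the weight $\varphi=(1-\frac1m)\log|s|^2$, and we obtain a section $g$. The equality
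\[
|g|^2=\big(|g|^2e^{-\varphi}\big)\cdot\big(|s|^{2/m}\big)^{m-1}
\]
shows that $|g|^{2/m}$ is integrable. The equality
\[
|g|^2=\big(|g|^2e^{-\varphi}\kappa^{-bN}\big)\cdot\big(|s|^{2/q}\big)^{q(1-1/m)}\cdot\big(\kappa^N\big)^b
\]
shows that $|g|^{2/q'}$ is integrable, where
\[
q':=1+b+\Big(1-\frac1m\Big)q .
\]
So we can repeat the construction with $(g,q')$ in place of $(s,q)$. By Step two, we may start with $q=m$. The resulting sequence of exponents increases to the fixed point $m(1+b)$. The corresponding numbers $c=m/q$ decrease to $1/(1+b)$, and it remains to take $b$ close to $1/n$.
\end{proof}

\begin{remark}\label{peak}
If the Ricci curvature of $\omega$ is bounded below, then the section $t$ exists after replacing $A$ by a multiple $\ell A$. Indeed, let $\varphi_0$ be a compactly supported function, smooth outside $x_0$ and equal to $n\log|z|^2$ near $x_0$. For $\ell$ large we have $\Theta(\ell A-K_M)+\ddbar\varphi_0\geq\omega$. Let $\eta$ be a smooth, compactly supported section of $\ell A$ which is holomorphic and non-zero near $x_0$. By Proposition \ref{list}(b), we can solve $\dbar w=\dbar\eta$ with $w\in L^2(e^{-\varphi_0})$. Then $w(x_0)=0$, and we take $t=\eta-w$.
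\end{remark}

\begin{proof}[Proof of Theorem \ref{sections}]
The statement does not depend on the metrics chosen on $X$, so we take $\omega=\Theta(A)$. The manifold $\wt X$ is admissible. Let $\ell$ and $t\in H^0(\wt X,\ell A)$ be given by Remark \ref{peak}.

We fix a rational number $0<\delta<\ep/(2\ell)$. For all sufficiently large and divisible $m$, the bundle $mK_X+m\delta\ell A$ has a section on $X$ which does not vanish at the image of $x_0$. Its pull-back $\sigma$ is bounded. We take $m$ so large that $k:=(m\delta+1)\ell\leq\ep m$. Proposition \ref{iteration}, applied to $\ell A$, gives a section $s$ of $mK_X+kA$ with $s(x_0)\ne0$ and $|s|^{2c'/m}$ integrable, for some $c'\leq c$. Then (1) follows from Proposition \ref{list}(c).

Assume now that $K_X$ is big. By Kodaira's lemma, $rK_X-A$ has a non-zero section $e$ for some $r>0$. We choose $c'>\frac n{n+1}$ and $\ep>0$ such that $c'(1+r\ep)\leq c$, and we apply (1) with $c'$ and $\ep$. Then $se^k$ is a non-zero section of $(m+rk)K_X$ which belongs to $L^{2c'/m}$. Since $c'/m\leq c/(m+rk)$, we obtain (2).
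\end{proof}

\section{Criteria for uniruledness and algebraicity}

We prove a slightly more general form of Theorem \ref{main}.

\begin{theorem}\label{maps}
Let $X$ be a projective manifold of dimension $n$ with $K_X$ pseudo-effective, and let $\wt X\to X$ be a covering. Let $j:Y\to X$ be a holomorphic map from a compact K\"ahler manifold $(Y,\omega)$, whose image is not contained in $\mathbf B_-(K_X)$. Then each component $\wt Y$ of $Y\times_X\wt X$ satisfies
\[
4\lambda_0(\wt Y,\omega)\leq\frac n{n+1}\deg_\omega j^\star K_X .
\]
\end{theorem}

\begin{proof}
We choose $x_0$ in the image of $\wt Y$ and not over $\mathbf B_-(K_X)$, and we take $s$ as in Theorem \ref{sections}(1). Its pull-back to $\wt Y$ is non-zero, and it is in $L^{2c/m}$ by Proposition \ref{list}(c). Corollary \ref{degree} gives
\[
4\lambda_0(\wt Y,\omega)\leq c\,\big(\deg_\omega j^\star K_X+\ep\deg_\omega j^\star A\big).
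\]
We let $\ep\to0$ and $c\to\frac n{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and of Corollary \ref{curves}]
If $X$ is not uniruled, then $K_X$ is pseudo-effective by \cite{BDPP}. Theorem \ref{main} is thus the case $Y=X$ of Theorem \ref{maps}.

For the corollary, let $\wt X$ be the universal covering, and endow $Y=C$ with its metric of curvature $-1$. Then $\wt Y$ is the hyperbolic plane, so $4\lambda_0=1$. The area of $C$ is $4\pi(g-1)$, so $\deg_\omega j^\star K_X=\deg(j^\star K_X)/(g-1)$. The inequality follows.
\end{proof}

\begin{remark}\label{sharp}
Let $X$ be a compact ball quotient, and let $\wt X$ be the ball. If either part of Theorem \ref{sections} holds for some $c$, then the preceding argument gives $4n^2\leq c\cdot4n(n+1)$. Hence $c\geq\frac n{n+1}$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{fol}]
If $K_\cF$ is not pseudo-effective, then $\cF$ has positive slope for some movable class \cite{BDPP}. Its maximal destabilizing subsheaf is then an algebraic foliation with rationally connected leaves, by \cite{CP19}; see also \cite[Thm 5.1]{CP25}. So we assume that $K_\cF$ is pseudo-effective, and we look for a contradiction.

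Let $\omega$ be the K\"ahler metric, and let $A$ be an ample line bundle with $\Theta(A)\geq\omega$. We choose a point $x\notin\mathbf B_-(K_\cF)$. Let $M$ be the universal covering of the leaf through $x$, and let $x_0\in M$ lie over $x$. Since $\cF$ is regular and $X$ is compact, $M$ is complete with bounded curvature. Moreover, $K_M$ is the pull-back of $K_\cF$, and so is its metric.

We argue as in the proof of Theorem \ref{sections}, taking for $\sigma$ the pull-back of a section of $mK_\cF+m\delta\ell A$. We obtain a non-zero section $s$ of $mK_M+kA$ such that $f=|s|^{2c/m}$ is integrable. Here $k/m$ is as small as we wish, and $c$ is as close to $\frac r{r+1}$ as we wish. On $\{f>0\}$ we have
\[
\Delta\log f=c\,\Scal_M-\frac{2ck}m\tr_{\omega|_M}\Theta(A)\geq-c\Lambda-C\frac km ,
\]
where $C$ does not depend on $k$ and $m$. By Lemma \ref{test} and a passage to the limit, $4\lambda_0(M)\leq\frac r{r+1}\Lambda$. This contradicts the hypothesis.
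\end{proof}

\medskip

\noindent We turn to the K\"ahler case. Besides Ou's theorem, we need the following three results.

\begin{itemize}
\item \cite{Cam} The core of a compact K\"ahler manifold $X$ has a model $f:X'\to C$ of the following type. The map $\mu:X'\to X$ is a modification with $X'$ smooth, and $C$ is a projective manifold. The map $f$ has connected fibers, and it is smooth over the complement $C^\circ$ of a simple normal crossing divisor $D=\sum D_i$. Every prime divisor of $X'$ whose image in $C$ has codimension at least two is $\mu$-exceptional. Finally, $K_C+D_f$ is big, where
\[
D_f=\sum\Big(1-\frac1{m_i}\Big)D_i
\]
and $m_i$ is the smallest multiplicity of a component of $f^\star D_i$ dominating $D_i$.

\item \cite[Thm 1.4]{CP25} If $K_X$ is pseudo-effective, then every torsion-free quotient of $\Omega^1_X$ has pseudo-effective determinant.

\item \cite{BMP} A Galois covering of complete Riemannian manifolds with amenable group does not change $\lambda_0$.
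\end{itemize}

\begin{proof}[Proof of Theorem \ref{kahler}]
If $d=0$, then $G$ is amenable and $\lambda_0(\wt X)=0$. We assume from now on that $d>0$, and we fix $c>\frac d{d+1}$.
\medskip

\noindent $\bullet$ {\bf Step one.} \emph{A covering of the orbifold base.}
Let $H\subset G$ be the image of the fundamental group of a smooth fiber of $f$. The map $\pi_1(f^{-1}(C^\circ))\to\pi_1(X')=\pi_1(X)$ is onto. So the homotopy sequence of $f$ over $C^\circ$ shows that $H$ is normal, and that $\Gamma:=G/H$ is a quotient of $\pi_1(C^\circ)$. We set $\wh X:=\wt X/H$. Since $H$ is amenable, $\lambda_0(\wt X)=\lambda_0(\wh X)$.

Consider a component of $f^\star D_i$ of multiplicity $m_i$ which dominates $D_i$. A small loop around it is trivial in $X'$, and it is mapped to the $m_i$-th power of a loop around $D_i$. Thus $\Gamma$ is a quotient of the fundamental group of the orbifold $(C,D_f)$. Let $M\to(C,D_f)$ be the corresponding orbifold covering, and let $M^\circ$ be the part above $C^\circ$. Over $f^{-1}(C^\circ)$, the covering $\wh X':=X'\times_X\wh X$ is the pull-back of $M^\circ$.
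\medskip

\noindent $\bullet$ {\bf Step two.} \emph{There exists a non-zero $s\in H^0(M,mK_M)$ in $L^p$, with $p=2c/m$.}
An ample line bundle on $C$ has a metric whose curvature is an orbifold K\"ahler form on $(C,D_f)$, and we pull back these data to $M$. The proof of Theorem \ref{sections}(2) applies to $M$, with the local statements read in uniformizing charts. Only two global points have to be checked.

The first is admissibility. We take $\rho=\sum_{\gamma\in\Gamma}|\gamma|\,\chi\circ\gamma^{-1}$. Here $|\gamma|$ is the word length, and $\chi\ge0$ is a smooth, compactly supported function whose translates form a partition of unity. The word lengths occurring near a given point differ by a bounded amount, so $\rho$ has bounded derivatives.

The second is the $L^2$ estimate. We apply Proposition \ref{list}(b) on the manifold $M^\circ$, which has a complete K\"ahler metric pulled back from $C^\circ$. The weights are locally bounded above, so $L^2$ holomorphic sections on $M^\circ$ extend to the uniformizing charts.

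Since $K_M$ is the pull-back of the big $\mathbb Q$-divisor $K_C+D_f$, we obtain $s$. After replacing it by a power, we can assume that every $m_i$ divides $m$.
\medskip

\noindent $\bullet$ {\bf Step three.} \emph{Transfer to $\wh X$.}
Let $\cN\subset\Omega^1_X$ be the saturated conormal sheaf of the fibers of the core, and let $\cB:=\det\cN$. The pull-back $\wh s$ of $s$ is a non-zero section of $m\cB$, defined on the complement of an analytic subset of $\wh X$. We claim that it extends holomorphically to $\wh X$, and that it is in $L^p$.

Let $V'\Subset V$ be coordinate polydiscs in $C$ adapted to $D$. We put $m_i=1$ for the coordinates which do not define a component of $D$, and we consider the frame
\[
e_V:=\frac{(dz_1\wedge\dots\wedge dz_d)^{m}}{\prod z_i^{m(1-1/m_i)}}
\]
of $m(K_C+D_f)$. Along a component of $f^\star D_i$ of multiplicity $a\geq m_i$ which dominates $D_i$, the tensor $f^\star e_V$ has order at least
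\[
m(a-1)-ma\Big(1-\frac1{m_i}\Big)=m\Big(\frac a{m_i}-1\Big)\geq0 .
\]
Hence, as a section of $\mu^\star(m\cB)$, it can only have poles along $\mu$-exceptional divisors. We choose finitely many such $V'$ covering $C$. There is then an effective $\mu$-exceptional divisor $E$, with canonical section $s_E$, such that each $|s_E|\,|f^\star e_V|$ is bounded on $f^{-1}(V')$.

On each component $V_\alpha$ of the inverse image of $V$ in $M$, we write $s=g_\alpha e_V$. The mean value inequality in the uniformizing chart gives $\sum_\alpha\sup|g_\alpha|^p<\infty$, where the suprema are taken above $V'$. By Riemann's theorem, $s_E\,\mu^\star\wh s$ extends holomorphically to $\wh X'$. By Hartogs' theorem, $\wh s$ extends to $\wh X$.

The group $\Gamma$ permutes the $V_\alpha$ transitively, with finite stabilizers. So the corresponding pieces of $\wh X'$ above $f^{-1}(V')$ are translates of one relatively compact set. Now let $W'\Subset W\subset X$ be small balls, with lifts $W'_\gamma\Subset W_\gamma$ for $\gamma\in\Gamma$. Let $b_\gamma$ be the supremum of $|s_E|\,|\mu^\star\wh s|$ above $W_\gamma$. Since the action of $\Gamma$ is properly discontinuous, we have $\sum_\gamma b_\gamma^p<\infty$. We choose $\delta>0$ such that $|s_E|^{-\delta}$ is integrable on $X'$. Then
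\[
\sup_{W'_\gamma}|\wh s|^\delta\leq C\int_{W_\gamma}|\wh s|^\delta dV\leq C'\,b_\gamma^\delta ,
\]
with constants independent of $\gamma$. By Proposition \ref{list}(c), the claim is proved.
\medskip

\noindent $\bullet$ {\bf Step four.} \emph{Conclusion.}
Corollary \ref{degree} shows that $4\lambda_0(\wh X,\omega)\leq c\,\deg_\omega\cB$. As $X$ is not uniruled, $K_X$ is pseudo-effective \cite{Ou}. Therefore $K_X-\cB=\det(\Omega^1_X/\cN)$ is pseudo-effective by \cite{CP25}, and
\[
\deg_\omega\cB\leq\deg_\omega K_X=-S(\omega).
\]
We finish the proof by letting $c\to\frac d{d+1}$.
\end{proof}

\smallskip

\noindent Our arguments involve limits in $\tau$, $N$ and $m$, and they do not settle the case of equality.

\begin{question}
Assume that $S(\omega)<0$ and that equality holds in \eqref{ineq}. Does $\omega$ have constant holomorphic sectional curvature?
\end{question}

\begin{thebibliography}{99}

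\bibitem{BMP} Ballmann, W.; Matthiesen, H. and Polymerakis, P.: {\em On the bottom of spectra under coverings.} Math. Z. 288 (2018), 1029--1036.

\bibitem{BT} Bedford, E. and Taylor, B. A.: {\em A new capacity for plurisubharmonic functions.} Acta Math. 149 (1982), 1--40.

\bibitem{BC} Berndtsson, B. and Charpentier, Ph.: {\em A Sobolev mapping property of the Bergman kernel.} Math. Z. 235 (2000), 1--10.

\bibitem{BP} Berndtsson, B. and P\u aun, M.: {\em Bergman kernels and subadjunction.} arXiv:1002.4145.

\bibitem{BDPP} Boucksom, S.; Demailly, J.-P.; P\u aun, M. and Peternell, Th.: {\em The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension.} J. Algebraic Geom. 22 (2013), 201--248.

\bibitem{Cam} Campana, F.: {\em Orbifolds, special varieties and classification theory.} Ann. Inst. Fourier 54 (2004), 499--630.

\bibitem{CC} Campana, F. and Claudon, B.: {\em Abelianity conjecture for special compact K\"ahler 3-folds.} Proc. Edinb. Math. Soc. 57 (2014), 55--78.

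\bibitem{CP19} Campana, F. and P\u aun, M.: {\em Foliations with positive slopes and birational stability of orbifold cotangent bundles.} Publ. Math. IH\'ES 129 (2019), 1--49.

\bibitem{CP25} Cao, J. and P\u aun, M.: {\em Remarks on relative canonical bundles and algebraicity criteria for foliations in K\"ahler context.} arXiv:2502.02183.

\bibitem{Chen} Chen, B.-Y.: {\em Bergman kernel and hyperconvexity index.} Anal. PDE 10 (2017), 1429--1454.

\bibitem{Cheng} Cheng, S.-Y.: {\em Eigenvalue comparison theorems and its geometric applications.} Math. Z. 143 (1975), 289--297.

\bibitem{Dav} Davaux, H.: {\em An optimal inequality between scalar curvature and spectrum of the Laplacian.} Math. Ann. 327 (2003), 271--292.

\bibitem{Dem82} Demailly, J.-P.: {\em Estimations $L^2$ pour l'op\'erateur $\dbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete.} Ann. Sci. \'Ecole Norm. Sup. (4) 15 (1982), 457--511.

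\bibitem{DF} Donnelly, H. and Fefferman, C.: {\em $L^2$-cohomology and index theorem for the Bergman metric.} Ann. of Math. 118 (1983), 593--618.

\bibitem{Gro} Gromov, M.: {\em K\"ahler hyperbolicity and $L_2$-Hodge theory.} J. Differential Geom. 33 (1991), 263--292.

\bibitem{GZ} Guedj, V. and Zeriahi, A.: {\em Degenerate complex Monge--Amp\`ere equations.} EMS Tracts in Mathematics 26, 2017.

\bibitem{HW} Heier, G. and Wong, B.: {\em Scalar curvature and uniruledness on projective manifolds.} Comm. Anal. Geom. 20 (2012), 751--764.

\bibitem{Kol} Koll\'ar, J.: {\em Shafarevich maps and automorphic forms.} Princeton University Press, 1995.

\bibitem{LW} Li, P. and Wang, J.: {\em Comparison theorem for K\"ahler manifolds and positivity of spectrum.} J. Differential Geom. 69 (2005), 43--74.

\bibitem{Mun} Munteanu, O.: {\em A sharp estimate for the bottom of the spectrum of the Laplacian on K\"ahler manifolds.} J. Differential Geom. 83 (2009), 163--187.

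\bibitem{MW} Munteanu, O. and Wang, J.: {\em Bottom spectrum of three-dimensional manifolds with scalar curvature lower bound.} J. Funct. Anal. 287 (2024).

\bibitem{OAI} OpenAI: {\em The abelianity conjecture for special compact K\"ahler manifolds.} Preprint, September 2026, github.com/openai/math.

\bibitem{Ou} Ou, W.: {\em A characterization of uniruled compact K\"ahler manifolds.} arXiv:2501.18088.

\bibitem{Tam} Tam, L.-F.: {\em Exhaustion functions on complete manifolds.} In Recent advances in geometric analysis, Adv. Lect. Math. 11, 211--215. International Press, 2010.

\bibitem{WZ} Wang, Jinmin and Zhu, Bo: {\em Sharp bottom spectrum and scalar curvature rigidity.} arXiv:2408.08245.

\end{thebibliography}
\end{document}
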